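\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rema}[theorem]{Remark}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[Deciding orbital equivalence]{Deciding orbital equivalence of pseudo-Anosov flows on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudo-Anosov flow on a closed orientable 3-manifold is determined up to orbital equivalence by a finite object, called a geometric type with cycles, but every flow has infinitely many of these. In this paper, we give an algorithm that decides whether two geometric types with cycles describe orbitally equivalent flows. The flows may be non-transitive, they may have perfect fits and the manifolds may be toroidal. As a corollary, every transitive pseudo-Anosov flow has a computable canonical geometric type with cycles, which is a complete invariant of its orbital equivalence class.
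\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
Surgeries and gluings produce Anosov and pseudo-Anosov flows in great numbers, and it is seldom clear whether two constructions give the same flow. In this paper, a \emph{flow} is a topological pseudo-Anosov flow without 1-prongs on a closed, connected, orientable 3-manifold. Anosov flows are included and transitivity is not assumed. An \emph{orbital equivalence} is a homeomorphism sending oriented orbits to oriented orbits.

Several methods are available for comparing two flows:
\begin{enumerate}
\item By Markovian families. Iakovoglou associates a \emph{geometric type with cycles} to every Markovian family of a transitive Anosov flow, and proves that two flows sharing one are orbitally equivalent \cite[Theorem E]{Ia1}. He extends this to all pseudo-Anosov flows in \cite{Ia2}.
\item By the action of the fundamental group. A transitive flow is determined by the free homotopy classes of its periodic orbits and finitely many signs \cite{BM1,BFM}. Any flow is determined by the action on its circle at infinity \cite{BBM}. These invariants are infinite objects.
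\item By cutting along tori. Barbot and Fenley describe flows in Seifert pieces \cite{BF1,BF2}. Barthelm\'e and Paulet determine when two transitive flows glued from equivalent pieces are equivalent \cite{BP}.
\item By veering triangulations. Hall proves that orbital equivalence is decidable for flows \emph{without perfect fits} \cite{Hall}. The drilling algorithm of Parlak and Segerman \cite{PS} can certify that two veering triangulations come from the same flow.
\end{enumerate}

To our knowledge, Hall's theorem is the most general decision procedure so far. Apart from suspensions of toral automorphisms, it covers no Anosov flow and no flow on a toroidal manifold. The recent finiteness theorems on hyperbolic manifolds \cite{GL,BC} bound the number of flows, but do not by themselves tell two flows apart. Theorem E of \cite{Ia1} gives no information when the two geometric types with cycles differ. This leaves the following versions of Questions 1.1 and 1.2 of \cite{Ia1}.

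\begin{ques}
Can one select, by an effective procedure, a canonical geometric type with cycles for every transitive Anosov flow?
\end{ques}

\begin{ques}
Is it decidable whether two geometric types with cycles come from orbitally equivalent flows?
\end{ques}

\subsection{Comparing geometric types with cycles}
We answer both questions. The second answer is our main result.

\begin{main}\label{A}
There is an algorithm which, given geometric types with cycles of two pseudo-Anosov flows on closed orientable 3-manifolds, decides whether the flows are orbitally equivalent.
\end{main}

This turns the sufficient condition of \cite[Theorem E]{Ia1} into a classification.

\begin{main}\label{B}
To every transitive pseudo-Anosov flow $\Phi$ one can associate one of its geometric types with cycles, $\mathsf{T}(\Phi)$, computable from any other one, so that $\Phi_1$ and $\Phi_2$ are orbitally equivalent if and only if $\mathsf{T}(\Phi_1)=\mathsf{T}(\Phi_2)$. Moreover, there is an algorithm listing every orbital equivalence class of transitive pseudo-Anosov flows exactly once.
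\end{main}

The first step is to compute the global structure of the bifoliated plane. The terms below are recalled in Section \ref{s.prelim}.

\begin{main}\label{C}
Given a geometric type with cycles of a flow, one can decide whether two periodic leaves of its bifoliated plane intersect, and one can list the pivots up to the action of the fundamental group. In particular, it is decidable whether an Anosov flow is $\R$-covered.
\end{main}

Like Hall's recognition of perfect fits, the algorithm of Theorem \ref{A} runs two searches in parallel. One stops if the flows are equivalent and the other stops if they are not. The second search is the difficult one. The manifold may have infinitely many mapping classes, and a periodic orbit may be freely homotopic to infinitely many others, so there are infinitely many possible equivalences to rule out. We show that each of these infinite choices is either reduced to a finite one by a computable feature of the flow, or absorbed by a symmetry of the flow.

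Let us state what is not proved here. We give no complexity bound, and $\mathsf{T}(\Phi)$ is canonical only in the sense of being the first representative in a fixed list. Question 1.2 of \cite{Ia1} is phrased for geometric types \emph{without} cycles, so it allows unspecified surgeries on both flows. We do not treat that variant.

\subsection{Structure of the paper}
In Section \ref{s.prelim}, we collect the known results that we use.

In Section \ref{s.computing}, we prove Theorem \ref{C} and show that orbital equivalences can be enumerated.

In Section \ref{s.tori}, we encode a flow by a circular order and show that this order can be assembled from the pieces of the torus decomposition.

In Section \ref{s.ends}, we study the chains of lozenges bounding one piece and find the required symmetries.

Finally, in Sections \ref{s.A} and \ref{s.B} we prove Theorems \ref{A} and \ref{B}.

\section{Preliminaries}\label{s.prelim}
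Fix a flow $\Phi$ on $M$. Let $G=\pi_1(M)$ and let $\cP$ be the bifoliated plane of $\Phi$, endowed with an orientation, which $G$ preserves. By a \emph{suspension} we mean the suspension of a hyperbolic toral automorphism.

\subsection{The bifoliated plane}
We write $s(x)$ and $u(x)$ for the stable and unstable leaves of $x\in\cP$. The \emph{half-planes} of a leaf are the components of its complement; a singular leaf has at least three. The \emph{quadrants} at $x$ are the components of $\cP-(s(x)\cup u(x))$. A \emph{ray} is a stable or unstable separatrix of a periodic point, called its \emph{origin}. Two rays meet at most once, so the orientation of $\cP$ defines a $G$-invariant \emph{circular order} on the set of all rays.

A \emph{lozenge} is an open, trivially bifoliated region bounded by four rays, its \emph{sides}, which issue from two periodic points, its \emph{corners}, and make two perfect fits. A \emph{pivot} is a common corner of two lozenges that share a side. A point is \emph{special} if it is singular or a pivot. A \emph{chain} is a sequence $(L_i)_{i\in\Z}$ of distinct lozenges such that $L_i$ has corners $x_i$ and $x_{i+1}$.

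A \emph{conjugacy} between two flows is an isomorphism $\alpha:G_1\to G_2$ together with an $\alpha$-equivariant homeomorphism $h:\cP_1\to\cP_2$ that preserves the stable foliations and the unstable foliations.

The following facts are due mainly to Barbot and Fenley \cite{Ba1,Ba2,Fe1,Fe2,BF1}. See \cite{BM2} for an account in our generality, and \cite{RS} for (P2).

\begin{enumerate}
\item[(P1)] Two flows are orbitally equivalent if and only if there is a conjugacy between them. A stable leaf and an unstable leaf meet at most once. Two stable leaves that both meet two unstable leaves bound a rectangle with them, by an index count. Singular points are periodic and periodic leaves are dense. A leaf with non-trivial stabilizer contains exactly one periodic point $x$. This stabilizer is cyclic, and a non-trivial element fixing the rays of $x$ contracts one leaf of $x$ and expands the other.

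\item[(P2)] Two stable leaves, together with the leaves separating them, form a linearly ordered set. It is a finite union of intervals, each consisting of the leaves that meet a compact unstable arc (possibly a point). Consecutive intervals have equal or non-separated endpoints. Consequently, given three half-planes of stable leaves with disjoint closures, there is a set $Y$, made of one singular leaf or of two non-separated leaves, such that the three half-planes lie in distinct components of $\cP-Y$ and each leaf of $Y$ separates two of them.

\item[(P3)] The points fixed by non-trivial powers of an element $g\neq 1$ are the vertices of a tree whose edges are the lozenges with these corners. Two non-separated leaves are fixed by a common non-trivial element, which also fixes a pivot. Infinitely many pairwise non-separated leaves lie in the boundary of a scalloped region, as defined in (P5).

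\item[(P4)] If $G$ is virtually solvable, $\Phi$ is a suspension and has no lozenges. Otherwise $\cP$ has no infinite product region. If moreover it has no special point, then $\cP$ is \emph{skew}: the stable leaf space is a line with a fixed point free homeomorphism $\tau$, we have $\cP=\{(a,b): a<b<\tau(a)\}$, and $g\tau g^{-1}=\tau^{\pm1}$ according to whether $g\in G$ preserves or reverses the line. In that case the trees of (P3) are chains, and $\tau$ translates them by two lozenges. A flow on a Seifert manifold is skew, and is a geodesic flow up to finite covers.

\item[(P5)] If $\Phi$ is not a suspension, every subgroup $H\cong\Z^2$ of $G$ acts by translations on a chain, with infinite cyclic kernel. This chain is unique, unless consecutive lozenges always share a stable side or always share an unstable side. In that case $H$ is called \emph{scalloped}, and there is exactly one invariant chain of each of these two kinds. Both fill the same trivially bifoliated open set, a \emph{scalloped region}. It is bounded by the unstable leaves of the corners of the first chain and the stable leaves of the corners of the second, and its stabilizer is virtually $\Z^2$. In all cases, an element of $H$ with a fixed point acts trivially on an invariant chain.

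\item[(P6)] Every lozenge is the homeomorphic projection of a strip in $\widetilde M$ that is transverse to the flow, bounded by the orbits of the corners and invariant under their common stabilizer (a lifted Birkhoff annulus).
\end{enumerate}

We also use the following standard observation (see \cite{Fe1,BFM}).

\begin{rema}\label{r.noncorner}
Let $z$ lie inside a lozenge $L$. The two quadrants at $z$ containing no corner of $L$ contain no lozenge with corner $z$. Indeed, the sides of such a quadrant cross two disjoint sides of $L$. In particular, no pivot lies inside a lozenge.
\end{rema}

\subsection{Markovian families and presentations}
A \emph{Markovian family} $\cR$ is a finite union of $G$-orbits of rectangles of $\cP$ covering every germ of quadrant, in which two rectangles with overlapping interiors meet along a proper horizontal subrectangle of one and a proper vertical subrectangle of the other. Stable segments are horizontal. We use the following properties from \cite[\S\S3--4]{Ia1} and \cite{Ia2}.
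\begin{itemize}
\item $G$ acts freely on $\cR$. Each rectangle is tiled by the horizontal subrectangles cut out by its finitely many \emph{successors}, and by the vertical ones cut out by its \emph{predecessors}.
\item The rectangles containing a given germ of quadrant form a bi-infinite sequence, each term being a successor of the previous one. Iterated successors shrink to a stable segment, and iterated predecessors to an unstable one.
\item The sides of the rectangles lie on the leaves of the \emph{boundary periodic points}. These form finitely many $G$-orbits and include the singular points. Any other periodic point is interior to every rectangle containing it.
\item Except at a boundary periodic point, any two adjacent germs of quadrants lie in a common rectangle.
\end{itemize}

A \emph{presentation} of $\Phi$ consists of a finite presentation of $G$, representatives $R_1,\dots,R_n$ of $\cR/G$, and the ordered lists of successors and predecessors of each $R_i$, written in the form $gR_j$ with their relative orientations.

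A geometric type with cycles yields a presentation, as follows. The geometric type records the finite graph $\mathcal G$ of the successor relation on $\cR/G$, with the orders and the signs. The graph $\widetilde{\mathcal G}$ of the successor relation on $\cR$ is a regular cover of $\mathcal G$ with group $G$. The rectangles having a given point in their interior form a path in $\widetilde{\mathcal G}$. Hence $\widetilde{\mathcal G}$ has the homotopy type of the union of these interiors, which is $\cP$ minus the boundary periodic points and the boundary arc points of \cite[\S4]{Ia1}. So $G$ is the quotient of $\pi_1(\mathcal G)$ by the loops around these two kinds of points; see also \cite[\S\S7 and 9]{Ia1}. The loops of the first kind are the given cycles. Those of the second kind are finite in number and are read off the geometric type by following crossing successors and predecessors \cite[\S7.3]{Ia1}. From now on, flows are given by presentations.

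\subsection{Algorithms for 3-manifolds}\label{s.alg}
Since $M$ is aspherical, it is determined by $G$, and an exhaustive search finds a triangulation of $M$. We use the following results; see \cite{AFW,Ku,FW} for the first three and \cite{DG} for the last.
\begin{itemize}
\item The word, conjugacy and subgroup membership problems in $G$ are solvable, and so is the homeomorphism problem.
\item The torus (JSJ) decomposition, its graph of groups and the geometric structures of its pieces are computable.
\item The isomorphisms between the fundamental groups of two finite volume hyperbolic 3-manifolds form, modulo inner automorphisms, a finite computable set.
\item Let $\bar G$ be the fundamental group of a compact hyperbolic 2-orbifold, and let $\Aut(\bar G,\partial)$ be its group of automorphisms preserving the family of boundary subgroups. One can compute generators of $\Aut(\bar G,\partial)$, and decide whether two such groups are isomorphic by a map preserving these families.
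\end{itemize}
Recall also that the elements of $\Aut(\bar G,\partial)$ are induced by homeomorphisms of the orbifold.

\section{Computing in the bifoliated plane}\label{s.computing}
A presentation describes $\cP$ locally, so an intersection of two leaves can always be found by searching. Our first goal in this section is to certify that two leaves do \emph{not} intersect. We then deduce Theorem \ref{C} and enumerate conjugacies.

\subsection{Intersections of leaves}
\begin{lemm}\label{l.names}
Given a presentation, one can:
\begin{enumerate}
\item enumerate the periodic points and the rays, decide whether two of them are equal or lie in the same $G$-orbit, and compute the action of $G$, the stabilizers and the cyclic order of the rays at a point;
\item enumerate the pairs of rays that cross, and compute the cyclic order of the four branches at a crossing and the order of two crossings along a ray.
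\end{enumerate}
\end{lemm}
\begin{proof}
Let $x$ be periodic. The sequence of rectangles containing a germ of quadrant at $x$ is invariant under some $g\ne1$, so it is specified by $g$ and finitely many terms. Call it a \emph{name} of $x$. Conversely, every such periodic sequence of successors is a name. Equality of two names is a membership problem in $\langle g\rangle$, and two names lie in the same $G$-orbit when they project to the same cycle of $\mathcal G$.

A point that is not a boundary periodic point has a single name. For a boundary periodic point, we pass from the name at one quadrant to the name at the next as follows. Take a rectangle crossing the common ray, and follow its iterated successors (or predecessors) along the other side of the ray until the sequence becomes periodic. This lists all names of $x$ in cyclic order, and (1) follows.

A stable segment crossing a rectangle is described by the one or two sequences of iterated successors containing it. Such segments are ordered lexicographically, and a segment lies in $s(x)$ exactly when its sequences end like a name of $x$. The same holds for unstable segments. Now (2) follows, because two leaves meet if and only if they cross a common rectangle, and a ray is the increasing union of its intersections with the rectangles of a name.
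\end{proof}

\begin{lemm}\label{l.halfplane}
Given distinct periodic stable leaves $\ell,\ell'$, one can compute the half-plane of $\ell$ containing $\ell'$.
\end{lemm}
\begin{proof}
There are two situations in which Lemma \ref{l.names} gives the answer for both leaves.
\begin{enumerate}
\item[(a)] The two leaves meet a common periodic unstable leaf.
\item[(b)] Some $g$ fixes the rays of their periodic points $x,x'$ and contracts $u(x)$ and $u(x')$, and a third periodic stable leaf $m$ meets $u(x)$ and $u(x')$. Then the leaves $g^km$ accumulate on $x$ and $x'$. So the half-plane of either leaf that contains $m$ contains the other leaf.
\end{enumerate}
Search for a sequence $\ell=\ell_0,\dots,\ell_k=\ell'$ of periodic leaves in which consecutive terms satisfy (a) or (b), and $\ell_{i-1},\ell_{i+1}$ lie in different half-planes of $\ell_i$. Then $\ell'$ and $\ell_1$ lie in the same half-plane of $\ell$.

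The search succeeds: take the endpoints of the intervals in (P2). Non-separated pairs satisfy (b) by (P3). Endpoints and unstable arcs that do not lie in periodic leaves are regular, so they can be moved slightly into periodic leaves.
\end{proof}

\begin{prop}\label{p.order}
One can decide whether two periodic leaves meet, and compute the circular order of any three rays.
\end{prop}
\begin{proof}
Let $y$ be periodic and let $s\neq s(y)$ be a periodic stable leaf. Let $g$ fix the rays of $y$ and contract $u(y)$. We claim that $s$ meets $u(y)$ if and only if
\begin{enumerate}
\item $gs$ separates $s$ from $s(y)$, and
\item no $g$-invariant stable leaf separates $s$ from $s(y)$.
\end{enumerate}
These conditions are necessary, since $y$ is the only fixed point of $g$ in $u(y)$. Conversely, assume them. By (1), the leaves $g^ks$ decrease in the ordered set of (P2) going from $s(y)$ to $s$. Their infimum is $g$-invariant, so it is $s(y)$ by (2). Hence $g^ks$ meets $u(y)$ for large $k$, and so does $s$.

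By Lemma \ref{l.halfplane}, (1) is decidable and a failure of (2) can be found by searching. Running this search in parallel with the search for an intersection proves the first assertion.

Given three rays, search for a finite set of periodic leaves that contains them and has connected union. We now know all the crossings of these leaves, their order along each ray and the cyclic order at each vertex. We thus know a connected plane graph, and by tracing its faces we obtain the circular order of its unbounded edges.
\end{proof}

\subsection{Lozenges and pivots}
\begin{lemm}\label{l.lozenge}
Given a quadrant $Q$ at a periodic point $x$, one can decide whether $Q$ contains a lozenge with corner $x$, and if so compute its other corner.
\end{lemm}
\begin{proof}
By (P4) and \S\ref{s.alg}, we may assume that $\Phi$ is not a suspension. Let $g\ne1$ fix the rays of $x$. By (P3), a fixed point $y\in Q$ of $g$ is joined to $x$ by lozenges. There is only one lozenge between them exactly when some stable leaf meets both $u(x)$ and $u(y)$, and some unstable leaf meets both $s(x)$ and $s(y)$. Indeed, an intermediate corner would have a $g$-invariant leaf separating $x$ from $y$. So a lozenge can be found by searching.

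In parallel, search for two disjoint periodic leaves $u(p)$ and $s(q)$, with $p$ on the stable side of $Q$ and $q$ on its unstable side. Such a pair excludes a lozenge. Suppose that there is no such pair. By density, every $u(p)$ then meets every $s(q)$. We show that $Q$ contains a lozenge with corner $x$.

Since there is no infinite product region, the leaves $s(q)$ accumulate, as $q\to\infty$, on a leaf $\ell$ meeting $Q$. They also accumulate on every $g^k\ell$. If a power of $g$ fixes $\ell$, it has a fixed point in $Q$ and we conclude by (P3). Otherwise the leaves $g^k\ell$ lie in the boundary of a $g$-invariant scalloped region. By (P5), a power of $g$ fixes the chain of this region whose lozenges share stable sides. These sides accumulate on $\ell$, so one of their leaves lies between two leaves $s(q)$ and meets $u(x)$. This gives a second periodic point on $u(x)$, which is impossible.
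\end{proof}

The next argument is a quantitative form of Fenley's proof that pivots are discrete \cite{Fe1}; see also \cite{BBM}.

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{p.order}, it remains to list the pivots. Suppose that two pivots lie in the interior of one rectangle and that both have a shared side pointing upwards. Then the higher one lies in a lozenge of the lower one, contradicting Remark \ref{r.noncorner}. The same applies to the three other directions. So the interior of a rectangle contains at most four pivots.

If $x$ is not a boundary periodic point and its name projects to a primitive cycle of length $m$ in $\mathcal G$, the orbit $Gx$ meets the interiors of $R_1,\dots,R_n$ a total of $m$ times. Hence $m\le 4n$ if $x$ is a pivot. It suffices to apply Lemma \ref{l.lozenge} to these finitely many orbits and to the boundary periodic points. Finally, an Anosov flow is $\R$-covered exactly when it has no pivot.
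\end{proof}

\subsection{Enumerating conjugacies}
\begin{prop}\label{p.enumerate}
Given presentations of $\Phi_1$ and $\Phi_2$, one can enumerate all conjugacies between them, and evaluate each one on periodic points and rays.
\end{prop}
\begin{proof}
Let $\Gamma_i$ be the set of boundary periodic points of $\cR_i$. Consider an isomorphism $\alpha:G_1\to G_2$ and an $\alpha$-equivariant map $j$ from $\Gamma_1$ to the periodic points of $\cP_2$. This is a finite amount of data. Call it \emph{admissible} if, for every $R\in\cR_1$:
\begin{itemize}
\item the four leaves corresponding by $j$ to the sides of $R$ bound a rectangle $j(R)$;
\item the images of the successors of $R$ cut $j(R)$ into horizontal subrectangles in the corresponding order, and the images of its predecessors cut it likewise into vertical ones.
\end{itemize}
It suffices to check this on representatives, so admissibility is decidable by (P1) and Proposition \ref{p.order}.

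Let $(\alpha,j)$ be admissible, and let $(R^k)_{k\ge0}$ be a sequence of iterated successors. The rectangles $j(R^k)$ are distinct and lie in finitely many $G_2$-orbits. Lift them equivariantly to transverse rectangles in $\widetilde M_2$. The lifts have bounded size and go to infinity along a common orbit, so expansion by the flow forces $\bigcap_k j(R^k)$ to be a stable segment; this is the argument of \cite[Lemmas 3.9 and 3.10]{Ia1}. The same holds for predecessors. Matching the segments described by the same sequences therefore defines a homeomorphism $h_R:R\to j(R)$ preserving both foliations.

The maps $h_R$ and $h_{R'}$ agree on $R\cap R'$ when $R'$ is a successor of $R$. Hence all rectangles containing a germ of quadrant at a point $p$ give the same map on that germ. For two adjacent germs, these maps agree at the points of the common separatrix close to $p$, because a single rectangle covers both sides at such a point. By continuity they agree at $p$. We obtain a continuous $\alpha$-equivariant map $h:\cP_1\to\cP_2$ sending leaves into leaves of the same type.

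If $g\neq1$ fixes $x\in R$, then $h(x)$ is the unique fixed point of $\alpha(g)$ in $j(R)$, and a search finds it. The image of a ray is then identified by a periodic leaf crossing it.

Now enumerate the pairs of admissible data $(\alpha,j)$ and $(\alpha^{-1},j')$ whose maps $h,h'$ satisfy $h'h=\mathrm{id}$ on $\Gamma_1$ and $hh'=\mathrm{id}$ on $\Gamma_2$. For such a pair, $h'h$ fixes all crossings of leaves of $\Gamma_1$. These are dense, so $h'h=\mathrm{id}$, and likewise $hh'=\mathrm{id}$. Thus $(\alpha,h)$ is a conjugacy. Every conjugacy arises in this way from its restrictions.
\end{proof}

\section{Circular orders and the torus decomposition}\label{s.tori}
In this section and the next, flows are not suspensions. We show here that a conjugacy can be recovered from its action on rays, and that this action can be prescribed separately on each piece of the torus decomposition.

\subsection{From rays to conjugacies}
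Let $X_1$ and $X_2$ be sets of periodic points. A \emph{ray isomorphism} $X_1\to X_2$ is a bijection between their sets of rays that preserves the circular order, the type (stable or unstable) and the relation of having the same origin. The following lemma is an elementary variant of the rigidity theorem of \cite{BBM}.

\begin{lemm}\label{l.extension}
Let $X_i\subset\cP_i$ be $G_i$-invariant sets of periodic points whose stable leaves are dense and whose unstable leaves are dense. Let $\alpha:G_1\to G_2$ be an isomorphism. Every $\alpha$-equivariant ray isomorphism $X_1\to X_2$ is induced by an orientation preserving conjugacy.
\end{lemm}
\begin{proof}
The circular order determines which leaves cross, and which leaves separate two others. By (P1), rectangles bounded by leaves of $X_1$ thus correspond to rectangles bounded by leaves of $X_2$. On two corresponding rectangles we have monotone bijections between dense sets of stable segments and between dense sets of unstable segments, hence a homeomorphism.

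These homeomorphisms agree on overlaps, and the interiors of the rectangles cover the regular points. We obtain an equivariant homeomorphism between the complements of the singular points, preserving each foliation. It extends over the singular points, if there are any, since they are the isolated ends of these complements.
\end{proof}

\begin{lemm}\label{l.dense}
Let $X$ be a non-empty $G$-invariant set of periodic points. If the stable leaves of $X$ are not dense, some subgroup $\Z^2$ of $G$ preserves a non-empty connected subset of $\cP$ disjoint from them. The same holds for unstable leaves.
\end{lemm}
\begin{proof}
Split the singular leaves of the stable foliation of $M$ to obtain an essential lamination. Consider the closure of the leaves coming from $X$. It has a complementary region $N$ containing an open set of leaves. By \cite{GO}, $N$ is irreducible and $\pi_1$-injective, and its completion is the union of a compact core and of $I$-bundles. The boundary leaves are planes, annuli or M\"obius bands, so we may take these $I$-bundles over half-open annuli. The core then carries $\pi_1(N)$ and is bounded by spheres and tori. Hence $\pi_1(N)$ is cyclic or contains $\Z^2$.

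It is not cyclic. Indeed, a lift of $N$ contains a periodic leaf $s(x)$ and another periodic leaf meeting $u(x)$, and the stabilizers of these leaves intersect trivially by (P1). The projection of this lift to $\cP$ is the required set.
\end{proof}

\subsection{The two sides of a chain}\label{s.sides}
Fix $H\cong\Z^2$ in $G$, and let $X_H$ be the set of corners of its one or two chains. A quadrant at a point of $X_H$ is \emph{free} if it contains no lozenge of these chains.

A leaf entering a lozenge runs through lozenges that share sides, or through the scalloped region, until it reaches a free quadrant. It cannot leave that quadrant, since it meets each leaf at most once. So the closure of the union of the lozenges, together with the closed free quadrants, is saturated by both foliations and equals $\cP$. It follows that a ray with origin outside $X_H$ ends in a free quadrant, which we call its \emph{projection} to $X_H$. The ray lies between the two sides of that quadrant, and these are consecutive among the rays of $X_H$. Projections are computable by Proposition \ref{p.order}.

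A chain divides the rays and free quadrants at each of its corners into a left and a right \emph{sector}, each containing at least one ray. If $H$ is not scalloped, the left rays form a monotone sequence indexed by $\Z$ in the circular order, and so do the right rays. The two sequences converge to two cuts of the circular order, the \emph{ends} of $X_H$. If $H$ is scalloped, there are four such sequences, belonging alternately to the two chains, and four ends. In both cases every end is approached from both directions by rays of $X_H$.

A leaf of a corner is \emph{cutting} if it has both a left and a right ray. The leaf $s(x_i)$ is cutting unless $L_{i-1}$ and $L_i$ share an unstable side, and symmetrically for $u(x_i)$. So $X_H$ always has cutting leaves of both types.

By (P6), the strips over one chain of $H$ and the orbits of its corners form an $H$-invariant properly embedded plane $B\subset\widetilde M$. Call one component of $\widetilde M-B$ positive and the other negative. An orbit in a lozenge of this chain crosses $B$ once. An orbit in a sector of this chain, or in any free quadrant, misses $B$. These sectors and quadrants therefore have signs.

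Orbits passing near a corner arrive along a stable side of a lozenge and leave along an unstable side. Hence the two stable sides of a lozenge have one sign and its two unstable sides have the other. This has two consequences.
\begin{enumerate}
\item[(S1)] The two sectors at a corner have opposite signs, and the positive sector is alternately on the left and on the right.
\item[(S2)] If $H$ is scalloped, the free quadrants of one chain are all positive and those of the other are all negative. Indeed, say that $B$ is built on the chain with shared stable sides. All orbits cross $B$ in the same direction, towards the free quadrants of that chain, and some of them come from any given corner of the other chain.
\end{enumerate}

Let $T\subset\widetilde M$ be another $H$-invariant properly embedded plane. The tori $T/H$ and $B/H$ are homologous in $\widetilde M/H$. So the two components of $\widetilde M-T$ agree with those of $\widetilde M-B$ outside a bounded neighbourhood of $T$.

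\begin{lemm}\label{l.sides}
Let $H,H'\cong\Z^2$ preserve disjoint properly embedded planes $T,T'$, and suppose that $H\cap H'$ has rank at most one. Choose the signs for $H$ so that $T'$ is on the positive side of $T$. Then every $z\in X_{H'}-X_H$ lies in a free quadrant of $X_H$, and every free quadrant met by a leaf of $z$ is positive.
\end{lemm}
\begin{proof}
Let $t\in H'$ have no non-trivial power in $H$, and let $p\in\widetilde M$. The points $t^np$ stay at bounded distance from $T'$. Their distance to $T$ tends to infinity as $n\to\pm\infty$, since $T/H$ is compact and the cosets $Ht^n$ are distinct. So they are eventually on the positive side of $B$.

Let $k\neq1$ be an element of $H'$ fixing $z$. If no non-trivial power of $k$ lies in $H$, both ends of the orbit of $z$ are on the positive side. Since it crosses $B$ at most once, this orbit misses $B$, and $z$ lies in a positive free quadrant.

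Otherwise we may assume that $k\in H$. An element of $H$ has no fixed point in a lozenge of its chains. So $z$ lies in a free quadrant $Q$, at a corner $y$ fixed by $k$. By (P3), the chain of $H'$ through $z$ can leave $Q$ only through the unique lozenge of $Q$ with corner $y$. Hence one half of this chain stays in $Q$. This half contains the points $t^nz$, $n\ge0$, for some $t\in H'$ independent of $k$. By the first paragraph, $Q$ is positive.

In both cases the orbit of $z$ lies on the positive side, at positive distance from $B$, since it is periodic and the translates of $B$ are locally finite. Every orbit on a leaf of $z$ is asymptotic to it, and so visits the positive side. This gives the last assertion.
\end{proof}

\subsection{Gluing local isomorphisms}
Assume that $M$ is neither hyperbolic nor Seifert. Consider the Bass--Serre tree of its torus decomposition, with vertex groups $G_v$ and edge groups $G_e\cong\Z^2$. A vertex is of one of four kinds:
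\begin{itemize}
\item \emph{hyperbolic}; distinct edge groups at $v$ then intersect trivially;
\item \emph{free} or \emph{periodic}, when its piece is Seifert with hyperbolic base; distinct edge groups at $v$ then intersect in the group $\langle f\rangle$ of the fibre, and $v$ is periodic if $f$ has a fixed point in $\cP$;
\item \emph{Klein}, when its piece is the twisted $I$-bundle over the Klein bottle; there are then two edges at $v$, with the same group.
\end{itemize}
Put $X_e=X_{G_e}$. Let $X_v$ be the union of the sets $X_e$ over the edges at $v$, and let $X=\bigcup_vX_v$. When working at $v$, we choose the signs of every $X_e$ so that the piece of $v$ is on the positive side. The chains of $X_e$ can be found by searching, using Lemma \ref{l.lozenge}. Unless $v$ is Klein, the signs are then obtained by projecting a ray of another $X_{e'}$. The kind of a vertex is computable by (P5).

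\begin{lemm}\label{l.Xdense}
The stable leaves of $X$ are dense, and so are the unstable ones.
\end{lemm}
\begin{proof}
Suppose that $t$ translates a chain having a cutting stable leaf. Then every non-empty $t$-invariant connected set meets a translate of this leaf by a power of $t$. By Lemma \ref{l.dense}, it suffices to find such a $t$ in each $H\cong\Z^2$, for a chain with corners in $X$.

This is clear if $H$ is commensurable with an edge group. Otherwise $H$ is a non-peripheral subgroup of a free or periodic vertex group $G_v$, and contains a power of $f$. If $v$ is free, this power translates the chains of $X_v$ and we are done.

If $v$ is periodic, one chain $C$ of $H$ lies in the minimal $G_v$-invariant subtree of the tree of lozenges of $f$. This subtree is covered by the chains of $X_v$, since the base orbifold group does not split over a finite subgroup relative to its boundary. So the corners of $C$ lie in $X$. Apply Lemma \ref{l.sides} to the vertical plane preserved by $H$: the corners of $X_v$ fixed by $f$ occupy free quadrants of $C$ of both signs. By (S2), $H$ is not scalloped, so $C$ has cutting leaves of both types.
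\end{proof}

\begin{defi}
Let $v$ and $w$ be vertices for flows $\Phi_1$ and $\Phi_2$. A \emph{local isomorphism} from $v$ to $w$ consists of an isomorphism $\alpha:G_v\to G_w$, an $\alpha$-equivariant bijection $e\mapsto e'$ between the edges at $v$ and those at $w$, and an $\alpha$-equivariant ray isomorphism $\iota:X_v\to X_w$ sending each $X_e$ to $X_{e'}$.

Its \emph{boundary value} at $e$ is the triple $(e\mapsto e',\alpha|_{G_e},\iota|_{X_e})$, taken up to composition with elements of $G_1$ and $G_2$. A boundary value is \emph{trivial} if it is that of the identity.
\end{defi}

An orientation preserving conjugacy restricts to a local isomorphism at every vertex. Here is the converse. It is a counterpart for circular orders, without transitivity, of the gluing theorem of \cite{BP}.

\begin{prop}\label{p.glue}
Consider an isomorphism between the quotient graphs of the trees of $\Phi_1$ and $\Phi_2$, and a local isomorphism over each vertex. Suppose that the two boundary values along every edge agree. Then there is a conjugacy restricting to these local isomorphisms, up to elements of $G_2$.

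In particular, a local isomorphism from $v$ to itself with trivial boundary values is the restriction of a self-conjugacy.
\end{prop}
\begin{proof}
Lift a maximal subtree of the quotient graph. Compose the local isomorphisms with elements of $G_2$ so that they agree exactly along its edges. For each remaining edge, the equality of the boundary values provides an element of $G_2$, which we take as the image of the stable letter. By Bass--Serre theory, we obtain an isomorphism $\alpha:G_1\to G_2$, an equivariant isomorphism of the trees, and an equivariant family of local isomorphisms that agree along every edge.

An edge $e$ cuts the tree into two halves. Let $X^+$ and $X^-$ be the unions of the sets $X_v$ over these halves. Commensurable edge groups have the same chains. So Lemma \ref{l.sides} shows that $X^+\cap X^-=X_e$, and that the rays of $X^+-X_e$ and those of $X^--X_e$ project to free quadrants of opposite signs.

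The first property shows that the local maps define a bijection between the rays of the two sets $X$. By the second, the arc between two consecutive rays of $X_e$ contains rays of at most one of $X^+$ and $X^-$. Hence the circular order on a union of subsets of $X^+$ and $X^-$, both containing $X_e$, is determined by its restrictions to these two subsets. By induction over finite subtrees, our bijection is a ray isomorphism. We conclude by Lemmas \ref{l.extension} and \ref{l.Xdense}.
\end{proof}

\begin{rema}\label{r.far}
Let $e$ be a scalloped edge at a vertex $v$ that is not Klein. By (S2), one chain of $X_e$ has only negative free quadrants; we call it the \emph{far} chain. If $v$ is periodic, it is the chain not fixed by $f$. The rays of the far chain fill two arcs that contain no other ray of $X_v$. We may therefore modify a local isomorphism, equivariantly, by translating this chain by an element of $G_e$ that fixes the other chain. The result is a local isomorphism with the same boundary values.
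\end{rema}

\section{Chains with a common end}\label{s.ends}
A local isomorphism may slide each chain along itself. In this section we determine when such a sliding is possible. The key point is that two chains with a common end interlace as they do in a skew plane.

\subsection{Gates and junctions}
Let $H$ be non-scalloped, with chain $C$, and choose signs. A lozenge of $C$ is \emph{exiting} if its stable sides are positive, and \emph{entering} otherwise. A corner is a \emph{junction} if it has a positive free quadrant. The junctions cut $C$ into finite runs of lozenges, which we call \emph{gates}. A gate consists either of exiting lozenges sharing stable sides, or of entering lozenges sharing unstable sides.

\begin{defi}
$X_H$ is \emph{skew} for the chosen signs if $H$ is not scalloped, every gate has odd length, every junction $x$ has exactly one positive free quadrant $Q(x)$, and $Q(x)$ contains no lozenge with corner $x$.
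\end{defi}

In that case exiting and entering gates alternate. By periodicity and Lemma \ref{l.lozenge}, one can decide whether $X_H$ is skew.

\begin{prop}\label{p.match}
Let $H,H'$ be as in Lemma \ref{l.sides}, with $X_H\cap X_{H'}=\emptyset$. Choose the signs so that each of the planes $T,T'$ is on the positive side of the other.
\begin{enumerate}
\item If $X_H$ and $X_{H'}$ have a common end, both are skew.
\item If they have two common ends, their junctions can be indexed in order as $(x_n)_{n\in\Z}$ and $(z_n)_{n\in\Z}$ so that $z_n\in Q(x_n)$ and $x_n\in Q(z_n)$. If the gate from $x_n$ to $x_{n+1}$ is entering, it is crossed by $s(z_n)$ and $s(z_{n+1})$, and the gate from $z_n$ to $z_{n+1}$ is exiting. This \emph{matching} of the junctions determines the circular order of the rays of $X_H\cup X_{H'}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi$ be a common end. It is approached from both directions by rays of $X_{H'}$, hence by positive quadrants of $X_H$. By (S2), $H$ is not scalloped, and neither is $H'$. Let $C$ and $C'$ be the two chains, oriented towards $\xi$. In the first three steps we only consider corners close to $\xi$. A leaf of either chain is then cutting exactly when it has rays on both sides of $\xi$. A set lies \emph{beyond} a cutting leaf if it is in the half-plane of that leaf facing $\xi$. This orders linearly the cutting leaves of each type.

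\smallskip
\textit{Cutting leaves cross gates.} A cutting unstable leaf of $C'$ meets a left and a right free quadrant of $C$, both positive by Lemma \ref{l.sides}. It passes from one to the other through an exiting gate, which has odd length by (S1). It is contained in the union of this gate and of the two positive quadrants adjacent to it. In the same way, a cutting stable leaf of $C'$ crosses an entering gate of odd length.

\smallskip
\textit{The next gate is also crossed.} Let $\lambda$ be a cutting unstable leaf of a corner of either chain. Let $\lambda^+$ be the first cutting stable leaf at a later corner of the same chain. The lozenges between these two corners share unstable sides, so a stable leaf crossing one of them meets $\lambda$. Therefore $\lambda^+$ is the first cutting stable leaf beyond $\lambda$, among the leaves of both chains.

Denote the corners of $C$ by $y_i$ and its lozenges by $L_i$. Let a cutting unstable leaf $\lambda$ of $C'$ cross the gate $L_a,\dots,L_{b-1}$. The leaf $u(y_b)$ is cutting and lies beyond $\lambda$. Write $u(y_b)^+=s(y_j)$. Then $s(y_j)$ lies beyond $\lambda$, hence beyond $\lambda^+$. So the entering gate crossed by $\lambda^+$ lies between $y_a$ and $y_j$. The lozenges $L_a,\dots,L_{b-1}$ are exiting, so $\lambda^+$ crosses one of $L_b,\dots,L_{j-1}$. These share unstable sides, so it crosses $L_b$.

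Thus the next gate is entering and is crossed by $\lambda^+$. Repeating the argument with the two foliations exchanged, and using periodicity, we see that the gates of $C$ have odd length and alternate. In particular both leaves of a junction are cutting. The same holds for $C'$.

\smallskip
\textit{Junctions face junctions.} Let $z$ be a junction of $C'$. By the first step, the quadrant of $C$ containing $z$ is adjacent both to the exiting gate crossed by $u(z)$ and to the entering gate crossed by $s(z)$. It is therefore the only positive free quadrant at some junction $x$, and $x$ and $z$ are opposite vertices of a rectangle.

By symmetry, every junction of $C$ has such a partner in $C'$. Since $x$ lies in no lozenge of $C'$, the quadrant at $z$ containing $x$ is free. So the partner of $x$ is $z$, and this quadrant is flanked by two lozenges with corner $z$. If $Q(x)$ contained a lozenge with corner $x$, that lozenge would contain $z$, contradicting Remark \ref{r.noncorner}. By periodicity, this proves (1).

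\smallskip
\textit{Proof of (2).} With two common ends, the previous steps apply to all corners. So $z\mapsto x$ is a bijection between the junctions. It is monotone, because leaves of the same type are disjoint. The two rays bounding $Q(z_n)$ run through the two gates adjacent to $x_n$, the stable one through the entering gate, and they end in $Q(x_{n-1})$ and $Q(x_{n+1})$. This and the symmetric statement give the assertion about gates.

Finally, the positive quadrants of $C'$ divide its rays into blocks of consecutive rays. No ray of $C$ lies inside a block, and each block begins with a ray bounding some $Q(z_n)$. The position of every block among the rays of $C$ is therefore determined.
\end{proof}

If several chains have the same two ends, the circular order of their rays is given by two linear orders, one on each arc between the ends. It is thus determined by the pairwise matchings.

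\subsection{Hyperbolic pieces}
\begin{prop}\label{p.trichotomy}
Let $v$ be a hyperbolic vertex. At least one of the following holds:
\begin{enumerate}
\item[(i)] a non-trivial, non-peripheral element of $G_v$ fixes a special point;
\item[(ii)] $X_e$ is not skew for some edge $e$ at $v$;
\item[(iii)] the sets $X_e$, for $e$ at $v$, are skew and all have the same two ends.
\end{enumerate}
\end{prop}
\begin{proof}
Assume that (ii) and (iii) fail, so that the chains at $v$ are skew and have at least three distinct ends. Cutting stable leaves close to three such ends bound three half-planes with disjoint closures, each containing a half of a chain. By Lemma \ref{l.sides}, each half-plane meets a positive quadrant of $X_e$, for every $e$ at $v$. Let $Y$ be given by (P2). For every $e$ at $v$ we then have:
\begin{itemize}
\item[$(\star)$] three components of $\cP-Y$, and two half-planes of each leaf of $Y$, meet positive quadrants of $X_e$.
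\end{itemize}
By (P3), some $\gamma\ne1$ fixes the leaves of $Y$ and a special point. We show that $\gamma$ satisfies (i).

\smallskip
\textit{No non-trivial power of $\gamma$ lies in $G_e$.} Suppose otherwise. By (P5) and (P3), the periodic point of each leaf of $Y$ is joined to $X_e$ by lozenges. As $X_e$ is skew, this point is a corner or lies in a negative quadrant. In the second case the whole leaf, being invariant, lies in that quadrant, which contradicts $(\star)$.

So each leaf of $Y$ is the stable leaf of a corner. Such a leaf has positive quadrants in two of its half-planes if it is cutting, and in only one otherwise. By $(\star)$, $Y$ consists of two cutting leaves. But these are separated by the stable leaves crossing an exiting lozenge or an entering gate between them. This is a contradiction.

\smallskip
\textit{Each leaf $\ell$ of $Y$ meets a positive quadrant of $X_e$.} By the previous step, no leaf of $Y$ contains a corner. Suppose that $\ell$ meets no positive quadrant. By $(\star)$ it is not contained in one negative sector, so it crosses a lozenge, which must be exiting. The band between the stable leaves of the two corners of this lozenge consists of the lozenge and two negative quadrants. It contains $Y$, and its complement has only two components. This contradicts $(\star)$.

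\smallskip
\textit{Conclusion.} The periodic orbit in $\ell$ is forward asymptotic to an orbit on the positive side of the plane of $e$. So in forward time it stays within bounded distance of that side, for every $e$ at $v$. Suppose that $\gamma$ does not fix $v$. Then it translates an axis of the tree, or it fixes a vertex beyond some edge at $v$ and has no non-trivial power in the group of that edge. In both cases the forward orbit goes arbitrarily far into the negative side of some edge at $v$. Hence $\gamma\in G_v$, and it is not peripheral by the first step.
\end{proof}

\subsection{Free Seifert pieces}
The next statement reflects the resemblance between free pieces and geodesic flows established in \cite{BF2}. We derive it from Proposition \ref{p.match}. For closed Seifert manifolds, compare \cite{BF3}.

\begin{prop}\label{p.free}
Let $v$ be a free vertex and let $\bar G=G_v/\langle f\rangle$. The orientation preserving self-conjugacies that fix $v$ and have trivial boundary values induce a finite index subgroup of $\Aut(\bar G,\partial)$. If $M$ is Seifert, the orientation preserving self-conjugacies induce a finite index subgroup of $\Aut(G/\langle f\rangle)$.
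\end{prop}
\begin{proof}
Realize the universal cover of the base as a convex subset of $\mathbb H^2$. Its boundary geodesics correspond to the edges at $v$. Consider the groups $G_e$, and the groups $H=\langle c,f\rangle\cong\Z^2$ where $c$ projects to a non-peripheral hyperbolic element. Such an $H$ preserves the vertical plane over the axis of $c$, which is disjoint from the planes of the edges.

The fibre $f$ translates the chains of all these groups. So for any ray $r$, the limits of $f^nr$ as $n\to\pm\infty$ are ends of each of them. A group $G_e$ meets any other of these groups in $\langle f\rangle$, so they have no common corner. Proposition \ref{p.match} therefore applies, with two common ends.

Let $\cE$ be the set of exiting gates of all the sets $X_e$, ordered linearly by the stable leaves of their junctions. Let $\tau$ send each one to the next exiting gate of its chain. By Proposition \ref{p.match}, every other chain has exactly one exiting gate between $b\in\cE$ and $\tau(b)$. Thus $\tau$ is increasing, and the set $\cE/\tau$ of edges at $v$ is circularly ordered. The order of $\cE$ determines all the matchings.

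\smallskip
\textit{This circular order is that of the boundary geodesics, up to reversal.} Let $H$ be as above. There are edges on both sides of its plane, so $X_H$ is skew for both choices of signs. Every sector then has exactly two rays. So the gates are single lozenges, and they are entering alternately for the two choices of signs. A lozenge that is entering for one side is crossed by the stable leaves of exactly one exiting gate of each $X_e$ on that side. Hence the edges on one side of the axis of $c$ form an interval of $\cE/\tau$.

Now take four boundary geodesics $e_1,e_2,e_3,e_4$ in cyclic order. Endpoints of axes are dense among pairs of limit points. So one axis separates $\{e_1,e_2\}$ from $\{e_3,e_4\}$, and another separates $\{e_2,e_3\}$ from $\{e_4,e_1\}$. Therefore $\{e_1,e_3\}$ and $\{e_2,e_4\}$ are linked in $\cE/\tau$, which proves the claim.

\smallskip
\textit{Construction of the symmetries.} By the claim, every element of $\Aut(\bar G,\partial)$ acts monotonically on $\cE/\tau$, and so lifts to $\cE$. Let $\Lambda$ be the group of all these lifts. Let $\widehat G$ be its normal subgroup of lifts of inner automorphisms. The fibre acts on $\cE$ as a non-trivial power of $\tau$, so $G_v$ embeds in $\widehat G$ with finite index. Since $\widehat G$ is finitely generated, the normalizer of $G_v$ has finite index in $\Lambda$.

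Let $G_v^+$ be the subgroup of $G_v$ preserving the order of $\cE$. A finite index subgroup of the normalizer preserves this order and each of the finitely many $G_v^+$-orbits in $\cE$. An element $\lambda$ of this subgroup agrees on the gates of each chain with an element of $G_v^+$, and we let $\lambda$ act on the rays of that chain by this element. This is well defined, since an element fixing the gates of a chain fixes its rays. The resulting map preserves the matchings, hence the circular order. Together with conjugation by $\lambda$, it is a local isomorphism from $v$ to $v$.

These local isomorphisms have only finitely many boundary values. Indeed, on $G_e$ they preserve two independent cyclic subgroups, namely $\langle f\rangle$ and the kernel of the action on the chain, and $X_e$ has finitely many rays modulo $G_e$. So a further finite index subgroup has trivial boundary values, and we apply Proposition \ref{p.glue}.

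If $M$ is Seifert, take for $\cE$ the stable leaf space, with $\tau$ as in (P4). Then $\cE/\tau$ is the boundary circle of the base group. As above, the normalizer of $G$ has finite index in $\Lambda$. Its increasing elements commute with $\tau$, so they act on $\cP$ as self-conjugacies.
\end{proof}

\section{Proof of Theorem A}\label{s.A}
Let $\Phi_1$ and $\Phi_2$ be given. By (P1) and Proposition \ref{p.enumerate}, we have a search that stops exactly when they are orbitally equivalent. It remains to describe one that stops exactly when they are not.

We may assume that $M_1$ and $M_2$ are homeomorphic. If their groups are virtually solvable, both flows are suspensions. Their monodromies are computable, the direction of the flow being given by any periodic orbit. The flows are equivalent exactly when the monodromies are conjugate in $GL_2(\Z)$, which is decidable. We now exclude this case. We treat the two orientations of $\cP_2$ separately, so from now on all conjugacies preserve orientation.

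A ray isomorphism $X_H\to X_{H'}$ is determined by the image of one ray of each chain. Whether such images define an equivariant ray isomorphism can be checked on one period. We will repeatedly use the following observation.

\begin{rema}\label{r.project}
Suppose that a conjugacy sends $X_H$ to $X_{H'}$, and that we know the image of one ray whose origin is not in $X_H$. Then we know the image of its projection, and hence the conjugacy on the chain carrying this projection.
\end{rema}

\subsection{Manifolds with a non-trivial torus decomposition}
A \emph{candidate} from $v$ to $w$ consists of an isomorphism $\alpha:G_v\to G_w$, an equivariant bijection $e\mapsto e'$ of edges, and equivariant ray isomorphisms $X_e\to X_{e'}$ for representatives $e$ of the edges at $v$. This is a finite amount of data. A candidate has boundary values, whose equality is decidable.

A candidate is \emph{valid} if the translates of its ray isomorphisms together form a local isomorphism. If it is not valid, this is witnessed by finitely many rays. So by Proposition \ref{p.order}, a search detects invalid candidates.

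\begin{prop}\label{p.candidates}
For vertices $v$ of $\Phi_1$ and $w$ of $\Phi_2$, one can compute a finite set of candidates with the following property. For every conjugacy sending $v$ to $w$, one of the candidates is valid and has the same boundary values as the conjugacy.
\end{prop}
\begin{proof}
We may assume that $v$ and $w$ are of the same kind and have homeomorphic pieces. Their groups are Hopfian and have solvable membership problem, so one can decide whether a homomorphism $G_v\to G_w$ is an isomorphism. In each case below, we reduce the restriction of an unknown conjugacy to finitely many computable possibilities. We discard those that do not define a candidate.

\smallskip
\textit{Hyperbolic vertices.} After composing with an element of $G_w$, we may assume that $\alpha$ belongs to a finite computable list. Fix $\alpha$; it determines the bijection of edges.

It suffices to bound the image of one ray $r_0$ of $X_v$. Indeed, for each edge $e$, some $G_v$-translate of $r_0$ has its origin outside $X_e$ and projects to a positive quadrant. By Remark \ref{r.project}, this determines the map on $X_e$, except on a far chain. By Remark \ref{r.far}, we may reduce the map on a far chain to finitely many possibilities.

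Cases (i) and (ii) of Proposition \ref{p.trichotomy} are decidable, by Theorem \ref{C} and Lemma \ref{l.lozenge}. Take the first case that holds for $v$. If it is not also the first for $w$, no conjugacy sends $v$ to $w$.

In case (i), let $y$ be a special point whose stabilizer $\langle\gamma\rangle$ is a non-peripheral subgroup of $G_v$. Its image is a special point with stabilizer $\langle\alpha(\gamma)\rangle$. These points form a finite computable set, because we know the special points modulo $G_2$, the conjugacy problem is solvable, and the centralizer of $\alpha(\gamma)$ is a computable cyclic group. Take for $r_0$ a side of the projection of a ray of $y$ to some $X_e$.

In case (ii), let $X_e$ be non-skew; we may assume that $X_{e'}$ is non-skew too. Let $d\ne e$ be another edge at $v$. By Proposition \ref{p.match}, no end of $X_d$ is an end of $X_e$. So each end of $X_d$ lies between the two sides of a free quadrant of $X_e$. We find this quadrant by searching for two rays of $X_d$ that enclose the end and lie between its sides. The conjugacy sends these at most four quadrants to those obtained in the same way from $d'$ and $e'$. Take for $r_0$ a side of one of them.

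In case (iii), the matchings are computable, and they show whether a given element of $G_v$ exchanges the two ends. Suppose that some generator $k$ does; we may assume that $\alpha(k)$ does too. Sending a junction $x$ of $X_e$ to the junction of $X_e$ matched with $kx$ reverses the order of the junctions. So only one or two junctions are sent to themselves or to a neighbour. The conjugacy maps them to the analogous junctions for $\alpha(k)$, and we take for $r_0$ a ray of one of them.

Suppose finally that $G_v$ fixes both ends. Choose $N>0$ such that, on each chain at $v$, the translation by $N$ junctions towards a given end is realized by an element of its edge group. Performing all these translations at once preserves the matchings and commutes with $G_v$. It is thus a local isomorphism with trivial boundary values. After composing with one of its powers, the image of any chosen ray $r_0$ lies in a finite computable set.

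\smallskip
\textit{Free vertices.} Let $K\le\Aut(\bar G,\partial)$ be the finite index subgroup of Proposition \ref{p.free}. By Proposition \ref{p.enumerate}, we can enumerate $K$. Search for a finite set $S\ni1$ such that $\sigma S\subset SK$ for each $\sigma$ in a symmetric generating set of $\Aut(\bar G,\partial)$. The search succeeds, and then $SK=\Aut(\bar G,\partial)$.

After composing with a self-conjugacy having trivial boundary values, we may thus assume that the induced isomorphism $\bar\alpha$ of the base groups lies in a finite computable set. It determines the bijection of edges. After composing with a power of the fibre, the image $\iota(r_0)$ of a chosen ray $r_0$ also lies in a finite computable set. Remark \ref{r.project} now determines $\iota$ on every chain. For a generator $g$ of $G_v$, the element $\alpha(g)$ is the unique lift of $\bar\alpha(\bar g)$ sending $\iota(r_0)$ to $\iota(gr_0)$.

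\smallskip
\textit{A finite list of boundary values.} For the two remaining kinds, note first that the boundary values of all conjugacies lie in a finite computable set. If $e$ has a hyperbolic endpoint, $\alpha|_{G_e}$ has finitely many possibilities by \S\ref{s.alg}. Otherwise $\alpha|_{G_e}$ respects two independent directions: the two fibres of a Klein endpoint, or the fibres of the two endpoints. In each case there are finitely many ray isomorphisms $X_e\to X_{e'}$ modulo $G_{e'}$. We may therefore prescribe the boundary values at $v$.

\smallskip
\textit{Periodic vertices.} Let $f'$ be the fibre at $w$. The conjugacy sends the tree of lozenges of $f$ to that of $f'$. Choose a ray $r_0$ of $X_v$ whose origin lies in the first tree. After composing with an element of $G_w$, its image lies in a finite computable set. This image determines the map $\iota$ on the whole tree, and Lemma \ref{l.lozenge} computes it.

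The stabilizer of $\iota(r_0)$ in $G_w$ is $\langle f'\rangle$. For each generator $g_i$ of $G_v$, the relation $\alpha(g_i)\iota(r_0)=\iota(g_ir_0)$ thus gives $\alpha(g_i)=\gamma_i(f')^{n_i}$, with $\gamma_i$ computable and $n_i$ unknown. This determines the bijection of edges. Since $\langle f'\rangle$ is normal, the relations of $G_v$ and the prescribed restrictions to edge groups form a linear system in the integers $n_i$. If it has a solution, choose one. On each $X_e$, use a representative of the prescribed boundary value that agrees with $\iota$ on the chain fixed by $f$.

Suppose that the data come from a conjugacy. Then the chosen homomorphism agrees with that of the conjugacy on the fibre and modulo the fibre, so it is an isomorphism. The ray maps agree with the conjugacy up to translations of far chains. By Remark \ref{r.far}, the candidate is valid.

\smallskip
\textit{Klein vertices.} Here $X_v=X_e$, so we only need to extend the prescribed boundary value from $G_e$ to $G_v$. Fix $k\in G_v-G_e$ and $k'\in G_w-G_{e'}$, and write $\alpha(k)=k't$ with $t\in G_{e'}\cong\Z^2$. The relations of $G_v$, and equivariance on one ray of each chain, are linear conditions on $t$. Any solution gives a valid candidate.
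\end{proof}

Consider the finitely many ways of choosing an isomorphism of the quotient graphs and, over each vertex, one of these candidates, so that the boundary values agree along every edge. If a conjugacy exists, Proposition \ref{p.candidates} shows that one of these systems consists of valid candidates. The converse holds by Proposition \ref{p.glue}. So there is no conjugacy exactly when every system contains an invalid candidate, and a search detects this. This proves Theorem \ref{A} when the torus decomposition is non-trivial.

\subsection{Seifert and hyperbolic manifolds}
Here the leaves of any $G$-orbit of periodic points are dense, by Lemma \ref{l.dense}. Indeed, in the hyperbolic case there is no subgroup $\Z^2$. In the Seifert case every such subgroup contains a power of the fibre, which acts without fixed points on both leaf spaces, and these are lines.

Fix a ray $r_0$ in $\cP_1$, with origin $x$. An isomorphism $\alpha$ and an image of $r_0$ prescribe a map on the rays of $G_1x$, by the cyclic order at $x$ and equivariance. By Lemma \ref{l.extension}, this map comes from a conjugacy if and only if it is a well defined ray isomorphism, and a search detects a failure. It therefore suffices, for a suitable $r_0$, to compute a finite list of such pairs, one of which comes from a conjugacy whenever a conjugacy exists.

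If $M_1$ is Seifert, choose a maximal subgroup $H\cong\Z^2$ containing the fibre, and a ray $r_0$ of $X_H$. The argument for free vertices applies, with the conjugates of $H$ in place of the edge groups.

If $M_1$ is hyperbolic, we may take $\alpha$ in a finite computable list. If there is a special point, take it as $x$; its image lies in a finite computable set, as in case (i) above. Otherwise we may assume, by Theorem \ref{C}, that both planes are skew. There are two cases.

Suppose that some $g\in G_1$ reverses the stable leaf space. It has a unique fixed point, which we take as $x$. Then $\alpha(g)$ must also reverse the leaf space, and $x$ must go to its unique fixed point.

Suppose now that neither group reverses its leaf space. Take any periodic $x$, fixed by $g\neq1$. We can decide whether $\alpha(g)$ has a fixed point. Indeed, it has none exactly when one of its powers moves a given periodic leaf $\ell$ past $\tau(\ell)$, and $\tau(\ell)$ is computable by Lemma \ref{l.lozenge}; so we run both searches. If there are fixed points, they are the corners of a chain, and the self-conjugacy $\tau$ permutes them with two orbits. We may thus assume that $x$ goes to one of two consecutive corners.

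This finishes the proof of Theorem \ref{A}. \qed

\section{Proof of Theorem B}\label{s.B}
Every transitive pseudo-Anosov flow has a Birkhoff section \cite{Fr,Br}. It is therefore obtained from the mapping torus of a pseudo-Anosov homeomorphism $\psi$ of a compact oriented surface with boundary, by collapsing each boundary torus along a slope that produces at least two prongs. Conversely, every such choice gives a transitive pseudo-Anosov flow.

These choices can be enumerated. The algorithm of \cite{BH} recognizes pseudo-Anosov mapping classes, and produces the prongs and a Markov partition of $\psi$ with the punctures on the boundaries of the rectangles. Lift the rectangles to the bifoliated plane. Successively delete the orbits of rectangles that have a single successor or a single predecessor, as in \cite[\S2]{Ia1}. We obtain a Markovian family with an explicit presentation, the group being that of the mapping torus modulo the slopes. Its geometric type with cycles is computable by Lemma \ref{l.names}.

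Fix once and for all the resulting computable list $\mathsf T_1,\mathsf T_2,\dots$. Let $\mathsf T(\Phi)$ be its first term whose flow is orbitally equivalent to $\Phi$. This is a geometric type with cycles of $\Phi$, it depends only on the orbital equivalence class of $\Phi$, and Theorem \ref{A} computes it. If $\mathsf T(\Phi_1)=\mathsf T(\Phi_2)$, the flows are equivalent by \cite[Theorem E]{Ia2}. Finally, by using Theorem \ref{A} to delete every term equivalent to an earlier one, we obtain a list without repetition. \qed

\end{document}
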